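\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem{thm}[subsection]{Theorem}

\newcommand{\on}{\operatorname}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bO}{\mathbf O}
\newcommand{\bR}{\mathbf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
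\newcommand{\fp}{\mathfrak p}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\hsl}{\widehat{\mathfrak{sl}}}
\newcommand{\hs}{\widehat{\mathfrak s}}
\newcommand{\GL}{\on{GL}}
\newcommand{\SL}{\on{SL}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\LS}{\on{LocSys}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\IndCoh}{\on{IndCoh}}
\newcommand{\Dmod}{D\on{-mod}}
\newcommand{\Dco}{D^{\on{co}}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\cHom}{\mathcal H\!\mathit{om}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\tr}{\on{tr}}
\newcommand{\ind}{\on{ind}}
\newcommand{\res}{\on{res}}
\newcommand{\Vac}{\on{Vac}}
\newcommand{\fg}{{\on{fg}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dbkts}[1]{[\![#1]\!]}
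\newcommand{\dprts}[1]{(\!(#1)\!)}

\begin{document}

\title{The Braverman--Finkelberg conjecture on $\Dmod(\Gr_{\GL(2)})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman and Finkelberg conjectured that the derived category of all $D$-modules on the affine Grassmannian of $\GL(n)$ is the category of ind-coherent sheaves on a stack of chains of local systems on the punctured disc. For $n=2$ they identified the fibers of the two categories over the stack of rank one local systems. We prove the conjecture itself for $n=2$, including its compatibility with the Hecke action and with local class field theory. The proof uses a hidden loop group symmetry of the coherent side, which comes from the affine Lie superalgebra of $\mathfrak{psl}(2|2)$.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{General notation}
The ground field is $\CC$. Put $\cO=\CC\dbkts z$, $\cK=\CC\dprts z$, $G=\GL(2)$ and $\Gr=G(\cK)/G(\cO)$. We write $\IC^\lambda$ for the irreducible spherical $D$-modules on $\Gr$, and $\LS_n$ for the stack of rank $n$ local systems on $\on{Spec}\cK$. Derived categories are dg categories, and brackets are supercommutators.

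If $S\to X$ is a map from a smooth scheme and $\cF\in\Dmod(X)$, then $\cF|_S$ is the $!$-pullback of $\cF$. We regard it as a complex of left $D$-modules, normalized by $\omega_X|_S=\bO_S$.

\subsection{The conjecture}
Let $\cW_n^{\on{triv}}$ be the derived stack of chains of horizontal maps $\cE_1\to\dots\to\cE_n$, where $\cE_i\in\LS_i$ and $\cE_n$ comes from $\on{pt}/\GL(n)$. Braverman and Finkelberg (\cite{BF0} and \cite[Conjecture 1.3]{BF}) predict a $\Rep(\GL(n))$-linear equivalence
\[
\Dmod(\Gr_{\GL(n)})\simeq\IndCoh(\cW_n^{\on{triv}}).
\]

For $n=2$ they predict more. Fix a two-dimensional vector space $V$. The stack $\cW=\cW_2^{\on{triv}}$ classifies rank one local systems with a horizontal map to $V\otimes\cK$, modulo $\GL(V)$. Thus $\QCoh(\LS_1)$ acts on $\IndCoh(\cW)$. On the other side, $\cK^\times$ acts on $\Gr$ through $\eta(t)=\on{diag}(t,1)$. Local geometric class field theory (\cite{La}, \cite[Theorem 1.5]{BF}) is a monoidal equivalence $\Dmod(\cK^\times)\simeq\QCoh(\LS_1)$, so these two structures can be compared.

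\begin{conj}[{\cite[Conjecture 1.6]{BF}}]\label{conj}
There is an equivalence $\Dmod(\Gr)\simeq\IndCoh(\cW)$ which matches the Hecke action with the action of $\Rep(\GL(V))$, and the action of $\Dmod(\cK^\times)$ through $\eta$ with the action of $\QCoh(\LS_1)$.
\end{conj}

Two conventions have to be fixed. First, $\cW$ has infinite type. We define $\IndCoh(\cW)$ in \S\ref{indcoh} by approximation with stacks of finite type, on the model of \cite{HR}.

Second, class field theory has to be normalized. The Contou-Carr\`ere symbol attaches to $t\in\cK^\times$ a line bundle $\cP_t$ on $\LS_1$, and we let $\delta_t$ act on $\IndCoh(\cW)$ by $\cP_t[\on{val}t]$. The shift is the analogue of the factor $|t|^{1/2}$ in a zeta integral. We show in \S\ref{shift} that it cannot be omitted.

\subsection{The main result}
Let $\cA$ be the abelian category of smooth $\GL(V)$-equivariant modules over the affinization of $\mathfrak{psl}(2|2)$ whose restriction to one of the two copies of $\hsl_2$ is integrable of level one. The precise definition is in \S\ref{psl}. The superscript $\fg$ denotes finitely generated objects.

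\begin{thm}\label{thm}
\begin{enumerate}
\item The category $\cA$ is locally Noetherian, and $\IndCoh(\cW)$ is equivalent to the ind-completion of $D^b(\cA^\fg)$.
\item There is a fully faithful functor $\Phi\colon\Dmod(\Gr)\to\IndCoh(\cW)$ which is linear over $\Dmod(\cK^\times)\simeq\QCoh(\LS_1)$.
\item The functor $\Phi$ is an equivalence, and it is also linear over $\Rep(\GL(2))\simeq\Rep(\GL(V))$.
\end{enumerate}
In particular, Conjecture \ref{conj} holds.
\end{thm}

The three parts are proved in the next three sections. Part (1) reveals a symmetry under $G(\cK)$ which is not visible on $\cW$, and $\Phi$ is obtained by moving the vacuum module around with this symmetry.

\medskip\noindent
{\bf Remarks.}
The main theorem of \cite{BF} identifies the fibers of the two categories over each point of $\LS_1$. Theorem \ref{thm} gives such an identification by base change, and our proof does not use that result. The closest theorem which holds over all of $\LS_1$ is due to Hilburn and Raskin \cite{HR}. It treats the analogue of $\cW$ with $\dim V=1$, where the other side is $\Dmod(\cK)$, and its proof goes through an explicit action of Weyl algebras. Unramified statements in higher rank are proved in \cite{BFGT}.

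The role of $\mathfrak{psl}(2|2)$ comes from physics. Its level one vertex algebra was proposed as a boundary algebra of the theory $T[SU(2)]$ by Creutzig and Gaiotto \cite{CG}. The idea that line operators are modules over such an algebra, through Koszul duality, is developed in \cite{CCG}; see also \cite{BCDN}. Part (1) carries out this idea for all smooth modules. Our test for full faithfulness is a $D$-module variant of the criterion of Bondal and Orlov \cite{BO}.

We do not prove the conjecture for $n\geq3$. There the gauge group is not commutative, and we have no analogue of part (1).

\section{Proof of Theorem \ref{thm}(1)}

We first define $\IndCoh(\cW)$. Koszul duality turns it into a category of Clifford modules, and the Frenkel--Kac construction identifies these modules with objects of $\cA$.

\subsection{Coordinates}
A point of $\cW$ is a connection $d+a$ together with $f=\sum f_nz^{-n}\in V\dprts z$ such that $df=af$. The subgroup $1+z\cO$ of the gauge group acts simply transitively on $\cO\,dz$, so we may assume that $a=\sum_{j\geq0}a_jz^{-j-1}dz$. The remaining gauge group $\Gamma$ is the product of $\Gm$, $z^\ZZ$ and the formal group of $z^{-1}\CC[z^{-1}]$.

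Thus $\cW=\cW'/(\Gamma\times\GL(V))$, where the functions on $\cW'$ are generated by $a_j$, $f_n(\xi)$ and $\eps_n(\xi)$, for $j\geq0$, $n\in\ZZ$, $\xi\in V^*$. They have degrees $0,0,-1$, and
\[
d\eps_n=nf_n+\sum_{j\geq0}a_jf_{n-j}.
\]
We usually omit arguments in $V$ and $V^*$. Put $H=\Gm\times\GL(V)$ and $\bR_k=\CC[a_0,\dots,a_{k-1}]$. We write $J_0$ for the generator of $\Gm$, and $(m)$ for the twist by its character of weight $m$. The generators $f,\eps$ have weight $1$.

Let $\cM'$ be the dg category of $H$-equivariant dg-modules over this algebra which are \emph{smooth}: each vector is killed by all generators of sufficiently large index. Let $\cM$ be its $\Gamma$-equivariant version. An object of $\cM$ carries in addition commuting operators $J_n$ ($n<0$) and $T^{\pm1}$. They commute with $d$ and $H$, and for $y=f,\eps$ and $n\leq0$ they satisfy
\begin{equation}\label{gauge}
\begin{aligned}
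[J_n,y_m]&=y_{m+n},& [J_n,a_j]&=n\delta_{n+j,0},\\
Ty_mT^{-1}&=y_{m+1},& Ta_jT^{-1}&=a_j+\delta_{j,0}.
\end{aligned}
\end{equation}
The forgetful functor $\res\colon\cM\to\cM'$ has an exact left adjoint
\[
\ind M=\CC[T^{\pm1},J_{-1},J_{-2},\dots]\otimes M.
\]

For $t=z^mt_0\exp(\sum_{n>0}t_nz^n)$, tensoring with $\cP_t$ is the substitution
\begin{equation}\label{poinc}
J_0\mapsto J_0+m,\qquad J_{-n}\mapsto J_{-n}+nt_n,\qquad T\mapsto(-1)^mt_0^{-1}T.
\end{equation}
When $t$ varies, $\cP_t$ carries the connection $d-a_0\,d\log t_0-\sum_{n>0}a_n\,dt_n$. This is the kernel of class field theory.

\subsection{Ind-coherent sheaves}\label{indcoh}
We use the coderived category $\Dco$ in the sense of Becker \cite{PS}. It is the quotient of the homotopy category by the closure of the contractible objects under extensions and filtered colimits. Exact dg functors which commute with colimits descend to $\Dco$, and so do adjunctions between them. By \cite[Theorem 0.2]{PS}, the coderived category of a locally coherent abelian dg category is the ind-completion of the absolute derived category of its finitely presented objects. For complexes in a locally Noetherian category, it is the ind-completion of the bounded derived category of Noetherian objects.

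For $N\geq k\geq1$ let $Z_{k,N}$ be the quasi-smooth affine derived scheme with coordinates
\[
a_j\ \ (j<k),\qquad f_n\ \ (-N<n\leq N-k),\qquad\eps_m\ \ (k-N\leq m<N).
\]
An $H$-equivariant dg-module $M$ on $Z_{k,N}$ defines an object $\widetilde M$ of $\cM'$: let the generators of larger index act by zero, and adjoin freely those of smaller index. The same rule gives exact transition functors as $k$ and $N-k$ increase. Each is a quasi-smooth pullback followed by a direct image under a closed embedding.

The finitely presented objects of $\cM'$ are the $\widetilde M$ with $M$ finitely generated. Hence $\Dco(\cM')$ is the ind-completion of
\[
\Coh(\cW'/H):=\varinjlim\,\Coh(Z_{k,N}/H).
\]
For $X\in\Coh(\cW'/H)$, the object $\ind X\in\Dco(\cM)$ is the direct image of $X$ to $\cW$, and it is compact. \emph{We define $\IndCoh(\cW)\subset\Dco(\cM)$ to be the subcategory generated under colimits by these direct images.} The categories $\QCoh(\LS_1)$ and $\Rep(\GL(V))$ act on it by tensor product.

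\subsection{Clifford modules}
Let $\cC'$ be the abelian category of smooth $H$-equivariant modules over the following algebra. It has central generators $a_j$ ($j\geq0$) and generators $\psi_n(v)$, $\psi^*_n(\xi)$ of weights $-1$, $1$, where $n\in\ZZ$, $v\in V$, $\xi\in V^*$. The relations are the anticommutators
\begin{equation}\label{cliff}
[\psi_m,\psi_n]=[\psi^*_m,\psi^*_n]=0,\qquad
[\psi^*_m(\xi),\psi_n(v)]=\xi(v)(m\delta_{m+n,0}+a_{m+n}),
\end{equation}
where $a_j=0$ for $j<0$.

An object of $\cC$ is an object of $\cC'$ with commuting operators $J_n$ ($n<0$) and $T^{\pm1}$. We require \eqref{gauge} for $y=\psi^*$, and also
\begin{equation}\label{gauge2}
[J_n,\psi_m]=-\psi_{m+n},\qquad T\psi_mT^{-1}=\psi_{m-1}.
\end{equation}
The $J_n$ commute with $H$, but now $T$ has $H$-weight $\det(-2)$. The functors $\ind$, $\res$ and $\cP_t\otimes-$ are defined as before. Put $\cB=\Dco(\cC)$.

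\begin{lem}\label{noeth}
Finitely generated objects of $\cC'$ and $\cC$ are Noetherian. The category $\cB$ is generated by the objects $\ind X$ with $X\in\cC'^{\,\fg}$.
\end{lem}

\begin{proof}
A finitely generated object $X$ of $\cC'$ is killed by the $a_j$ with $j\geq k$, for some $k$. We forget the action of $H$ and use Noetherian induction on $\bR_k$. Thus we may assume that $X$ is killed by a prime ideal $\fp$, and that the claim holds for modules killed by larger ideals.

If $\fp=(a_0+c,a_1,\dots,a_{k-1})$ with $c\in\ZZ$, put $(i_0,l_0)=(c,-c)$. Otherwise put $(i_0,l_0)=(0,m)$, where $m\geq1$ is minimal such that $a_j\in\fp$ for all $j\geq m$. Let $\fm$ be the span of the $\psi^*_i$ with $i\geq i_0$ and the $\psi_l$ with $l\geq l_0$. By \eqref{cliff}, $\fm$ is isotropic over $\bR_k/\fp$, and over the fraction field it equals its own orthogonal. So the module $Q$ over $\bR_k/\fp$ induced from the trivial $\fm$-module is free, and it becomes irreducible over the fraction field.

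A nonzero submodule of $Q$ therefore contains $sQ$ for some $s\notin\fp$. Since $Q/sQ$ is Noetherian by induction, so is $Q$. Each generator of $X$ is killed by a subspace of finite codimension in $\fm$. Hence $X$ has a finite filtration by quotients of $Q$, and it is Noetherian.

By Kashiwara's lemma for the pairs $(a_j,J_{-j})$ with $j\geq k$, subobjects of $\ind X$ correspond to submodules of $\CC[T^{\pm1},J_{-1},\dots,J_{1-k}]\otimes X$. The latter is Noetherian by the Hilbert basis theorem for Ore extensions. So $\cC$ is locally Noetherian.

Finally, any $Y\in\cC^\fg$ equals $\CC[J_{-j}:j\geq k]\otimes Y_k$ for some $k$, where $Y_k$ is the joint kernel of the $a_j$ with $j\geq k$. The Koszul complex for $T,J_{-1},\dots,J_{1-k}$ is a finite resolution of $Y$ by sums of copies of $\ind Y_k$. This proves the last assertion.
\end{proof}

\begin{prop}\label{koszul}
There is an equivalence $\kappa\colon\IndCoh(\cW)\to\cB$ which is linear over $\Rep(\GL(V))$ and takes the action of $\cK^\times$ by $\cP_t[\on{val}t]$ to its action by $\cP_t$.
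\end{prop}

\begin{proof}
Let $\FF$ be the Fock space for odd operators $\psi_n(v)$, $\chi_n(\xi)$ of degrees $1$, $-1$ and weights $-1$, $1$, with $[\psi_m(v),\chi_n(\xi)]=\xi(v)\delta_{m+n,0}$. It is generated by an $H$-invariant vector $|0\ra$ killed by $\psi_n$ ($n\geq0$) and $\chi_n$ ($n>0$). The usual bilinear operators $J_n$ ($n<0$) and the shift $T$ act on $\FF$. They satisfy \eqref{gauge2}, and they act on $\chi$ as on $y$ in \eqref{gauge}. Here $T|0\ra=\psi_{-1}(v_1)\psi_{-1}(v_2)|0\ra$ for a basis $v_1,v_2$ of $V$, so $T$ has degree $2$ and weight $\det(-2)$.

For $M\in\cM'$ put $\kappa(M)=M\otimes\FF$, with
\[
d=d_M-\sum_nf_n\psi_{-n},\qquad\psi^*_m=\eps_m+m\chi_m+\sum_{j\geq0}a_j\chi_{m-j}.
\]
The sums are finite on each vector. The operators $\psi,\psi^*$ anticommute with $d$ and satisfy \eqref{cliff}. If $M\in\cM$, we let $J_n$ and $T$ act diagonally; then \eqref{gauge} and \eqref{gauge2} hold.

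Now add the $\Gm$-weight to the cohomological degree, and multiply $d$ by $(-1)^{J_0}$. Then $\kappa(M)$ is a complex in $\cC'$, respectively in $\cC$. The functor $\kappa$ is exact and commutes with colimits, $\ind$ and $\res$. It also commutes with tensoring by representations of $\GL(V)$ and by flat sheaves on $\LS_1$, except that the regrading gives $\kappa(M(1)[1])=\kappa(M)(1)$. This proves the stated compatibilities.

It suffices to show that $\kappa\colon\Dco(\cM')\to\Dco(\cC')$ is an equivalence. Indeed, by adjunction $\kappa$ is then fully faithful on the compact objects $\ind X$, and their images are compact generators of $\cB$ by Lemma \ref{noeth}.

Let $\on{Cl}_{k,N}$ be the Clifford algebra over $\bR_k$ on $\psi_n,\psi^*_n$ with $k-N\leq n<N$. As in \S\ref{indcoh}, an equivariant module $X$ over it gives an object $\widetilde X\in\cC'$. The category $D^b(\cC'^{\,\fg})$ is the colimit of the bounded derived categories of finitely generated equivariant $\on{Cl}_{k,N}$-modules.

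Let $w\in\FF$ be a nonzero vector killed by $\chi_n$ ($n>N-k$) and $\psi_n$ ($n\geq k-N$). For $M\in\Coh(Z_{k,N}/H)$ consider the subcomplex
\[
\kappa_{k,N}(M)=M\otimes\Lambda(\chi_n:-N<n\leq N-k)\,w\subset\kappa(\widetilde M).
\]
It is a complex of $\on{Cl}_{k,N}$-modules, and it is the Koszul complex of $M$ for the $f_n$. So its cohomology is finite over $\bR_k$.

The functor $\kappa_{k,N}$ is the usual Koszul duality equivalence. Up to twist and regrading, its inverse takes $X$ to $X\otimes\CC[f]$, with $\sum f_n\psi_{-n}$ added to the differential and with $\eps_m=\psi^*_m$. One composition is identified with the identity by the Koszul resolution of the diagonal. For the other, embed $X$ in $X\otimes\Lambda(\chi)$ as the subspace on which the two actions of $\psi$ agree.

The subcomplex $\kappa_{k,N}(M)$ is killed by $\psi_n,\psi^*_n$ for $n\geq N$, so we get a map
\[
\widetilde{\kappa_{k,N}(M)}\longrightarrow\kappa(\widetilde M).
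\]
For $m<k-N$, use $\psi^*_m$ as a variable in place of $\eps_m$. The target then becomes the source tensored with the Koszul algebra on the $f_n,\chi_n$ with $n\leq-N$. The increasing filtration by degree in these variables is a filtration by complexes in $\cC'$, and its subquotients of positive degree are contractible. So the map is an isomorphism in $\Dco(\cC')$.

The same argument applies to the transition functors, and all these maps are compatible because they are induced by inclusions of subspaces. Passing to the colimit, we get $\Coh(\cW'/H)\simeq D^b(\cC'^{\,\fg})$, as required.
\end{proof}

\subsection{The superalgebra}\label{psl}
Let $A$ and $U$ be symplectic planes with bases $x_\pm$ and $u_\pm$, where $\la x_+,x_-\ra=\la u_+,u_-\ra=1$. Fix a symplectic form on $V$. For $x,x'\in A$ let $xx'\in\fsl(A)$ be the operator $\frac12(\la x,\cdot\ra x'+\la x',\cdot\ra x)$, and similarly for $U$.

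The Lie superalgebra $\fs=\mathfrak{psl}(2|2)$ has even part $\fsl(A)\oplus\fsl(U)$ and odd part $A\otimes U\otimes V$, with
\[
[x\otimes u\otimes v,\;x'\otimes u'\otimes v']=\la v,v'\ra\bigl(\la u,u'\ra\,xx'-\la x,x'\ra\,uu'\bigr).
\]
Its invariant form $(\cdot|\cdot)$ is $\tr_U-\tr_A$ on the even part, and the product of the three symplectic forms on the odd part. Let $\hs=\fs\dprts z\oplus\CC$, with
\[
[y_m,y'_n]=[y,y']_{m+n}+m\delta_{m+n,0}(y|y').
\]
An element $\gamma\in\GL(V)$ acts on $\fs$ through $\gamma$ on $V$ and $\on{diag}(\det\gamma^{-1},1)$ on $U$.

We define $\cA$ to be the category of smooth $\hs$-modules, with a compatible rational action of $\GL(V)$, on which $1\in\CC$ acts as the identity and $\hsl(U)$ acts integrably. Parity is given by the action of $-1\in\GL(V)$.

Let $E,h_U,F$ and $e_A,h_A,f_A$ be the standard bases of $\fsl(U)$ and $\fsl(A)$. Put
\begin{equation}\label{dict}
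\begin{gathered}
J=h_U,\qquad a=\tfrac12(h_U-h_A),\\
\psi^*(\la v,\cdot\ra)=x_+\otimes u_+\otimes v,\qquad\psi(v)=x_-\otimes u_-\otimes v.
\end{gathered}
\end{equation}

\begin{prop}\label{fk}
The formulas \eqref{dict} give an equivalence $\cC\simeq\cA$.
\end{prop}

\begin{proof}
For any of our operators write $y(z)=\sum y_nz^{-n-1}$.

\emph{Step 1: undoing the gauge fixing.}
Given $Y\in\cC$, form $\CC[a_{-1},a_{-2},\dots]\otimes Y$. For $n>0$ put $J_n=n\,\partial/\partial a_{-n}$, and add $2a_{-n}$ to $J_{-n}$. Multiply $\psi^*(z)$ by $\exp(\sum_{n>0}a_{-n}z^n/n)$, and $\psi(z)$ by the inverse series. Then \eqref{gauge}, \eqref{cliff} and \eqref{gauge2} hold for all integer indices. Moreover $[J_m,J_n]=2m\delta_{m+n,0}$, and $T$ commutes with $J_n$ for $n\neq0$.

Conversely, take a smooth module with these relations on which the $J_n$ ($n>0$) are locally nilpotent. By the Stone--von Neumann theorem for the pairs $(J_n,a_{-n})$, it arises in this way from the joint kernel of the $J_n$ ($n>0$). From now on we use this model of $\cC$.

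\emph{Step 2: the action of $\hsl(U)$.}
Put $E^-(z)=\exp(\sum_{n>0}J_{-n}z^n/n)$ and $E^+(z)=\exp(-\sum_{n>0}J_nz^{-n}/n)$, and set
\begin{equation}\label{vertex}
\begin{aligned}
E(z)&=E^-(z)\,T^{-1}(-z)^{J_0}E^+(z),\\
F(z)&=E^-(z)^{-1}\,T(-z)^{-J_0}E^+(z)^{-1}.
\end{aligned}
\end{equation}
By \cite{FK}, these formulas define an integrable action of $\hsl(U)$ of level one. Every smooth integrable module of level one arises in this way, for a unique $T$, because it is a sum of irreducible highest weight modules \cite{DLM}. The field $h_A=J-2a$ commutes with $J$. So it commutes with $\hsl(U)$ if and only if it commutes with $T$, that is, if and only if $Ta_jT^{-1}=a_j+\delta_{j,0}$.

\emph{Step 3: the odd fields.}
Let $y(w)$ be a field with $[J_n,y(w)]=w^ny(w)$. Normal ordering gives
\[
[E(z),y(w)]=(w-z)E^-(z)\bigl(T^{-1}y(w)-w^{-1}y(w)T^{-1}\bigr)(-z)^{J_0}E^+(z).
\]
So $y$ commutes with $E$ if and only if $Ty(w)T^{-1}=wy(w)$. The symmetric statement holds for fields of weight $-1$ and $F$. Together with Step 2, this shows that \eqref{dict} defines a functor $\cA\to\cC$. It is fully faithful because $\psi$, $\psi^*$ and $\hsl(U)$ generate $\hs$. It remains to extend an object of $\cC$ to an $\hs$-module.

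If $Ty(w)T^{-1}=wy(w)$, normal ordering also gives $(z-w)[F(z),y(w)]=0$. Hence $[F_n,y_m]=y'_{m+n}$ for a field $y'$. Since $TF_nT^{-1}=F_{n-2}$, we have
\[
[J_n,y'(w)]=-w^ny'(w),\qquad Ty'(w)T^{-1}=w^{-1}y'(w).
\]
So $y'$ commutes with $F$, and $[E_n,y'_m]=[J_n,y_m]=y_{m+n}$. Thus $y,y'$ transform under $\hsl(U)$ as the basis $u_+,u_-$ of $U$.

Apply this to $\psi^*$, and the symmetric argument to $\psi$. We obtain fields $p^\pm(u,v)$, which will represent $x_\pm\otimes u\otimes v$. They have the correct brackets with $\hsl(U)$ and $h_A$.

\emph{Step 4: the remaining relations.}
The difference between $[p^+(u,v)_m,p^-(u',v')_n]$ and its required value is $\fsl(U)$-equivariant in $u\otimes u'$. It vanishes on $u_+\otimes u_-$ by \eqref{cliff}. This vector generates $U\otimes U$, so the difference is zero.

Next, $[p^+(u_+,v)_m,p^+(u_+,v')_n]=0$. Taking brackets with all $F_l$, and then once more with $F_0$, we find that
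\[
[p^+(u,v)_m,p^+(u',v')_n]=\la u,u'\ra\,c_{m+n}(v,v')
\]
for some field $c$. The left side is symmetric, so $c$ is antisymmetric in $v,v'$. We define $e_A$ by $c(v,v')=\la v,v'\ra e_A$, and we define $f_A$ similarly from $p^-$. Now all brackets between odd elements are correct.

The field $p^+(u,v)$ anticommutes with $p^+(u,v')$ and with $p^+(u',v)$. For suitable $u',v'$ the bracket of the last two is $e_A$, so $[e_A,p^+]=0$. To compute $[e_A,p^-]$, write $e_A$ as a bracket of two fields $p^+$ and use the Jacobi identity. Only brackets already verified occur, so the result agrees with the one in $\hs$. The same applies to $f_A$.

Finally, modulo the center, the even part of $\hs$ is spanned by brackets of odd elements. So the relations between even elements follow from the Jacobi identity.
\end{proof}

Lemma \ref{noeth} and Propositions \ref{koszul} and \ref{fk} prove Theorem \ref{thm}(1). From now on we identify $\cC$ with $\cA$, and $\IndCoh(\cW)$ with $\cB$.

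\section{Proof of Theorem \ref{thm}(2)}

\subsection{Modules supported at one local system}
Our constructions make sense over any algebraically closed field $L\supset\CC$ and commute with extension of scalars. Let $\sigma=(\sigma_j)$ be an $L$-point of some $\on{Spec}\bR_k$. It defines the trivial local system exactly when $\sigma_0\in\ZZ$ and $\sigma_j=0$ for $j>0$; in that case we take $\sigma=0$.

Let $\cC_\sigma\subset\cC_L$ consist of the modules on which the $a_j-\sigma_j$ ($j>0$) are locally nilpotent and $a_0$ is locally finite with eigenvalues in $\sigma_0+\ZZ$. Put $\nu=a_0-\sigma_0$. Let $\fh_\sigma=L\nu$ if $\sigma$ is nontrivial. Let $\fh_0=V(-1)\oplus V^*(1)\oplus L\nu$ be the Heisenberg superalgebra spanned by $\psi_0,\psi^*_0,a_0$.

\begin{lem}\label{fiber}
The category $\cC_\sigma$ is equivalent to the category of $H$-equivariant $\fh_\sigma$-modules on which $\nu$ is locally nilpotent. Its finitely generated objects have finite length. Their Ext groups in $\cC_L$ are the $H$-invariants in their Ext groups over $\fh_\sigma$.
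\end{lem}

\begin{proof}
For $Y\in\cC_\sigma$, let $Y^\flat$ be the subspace on which $a_j=\sigma_j$ for $j>0$ and $\nu$ is locally nilpotent. By Kashiwara's lemma and \eqref{gauge}, $Y=\ind Y^\flat$.

The pairing \eqref{cliff} is the residue pairing composed with $d+a$. Over $L[\nu]/\nu^r$ this operator is invertible if $\sigma$ is nontrivial. If $\sigma=0$, it is invertible on the span of the nonzero modes. The smooth modules over the corresponding nondegenerate Clifford algebra are multiples of the Fock module. So $Y^\flat$ is the tensor product of the Fock module and an $\fh_\sigma$-module. This proves the first two assertions.

The functor of taking the largest subobject in $\cC_\sigma$ can be computed after applying $\res$, and $\res$ preserves injectives. In $\cC'$ the $a_j$ are central, so by the Artin--Rees argument this functor has no higher derived functors on $\cC_\sigma$. Hence Ext groups in $\cC_\sigma$ and $\cC_L$ agree. The same argument applies to the central element $\nu$ of $\fh_\sigma$.
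\end{proof}

Let $\Vac\in\cC_0$ be the simple object corresponding to the trivial $\fh_0$-module. The Chevalley complex gives
\[
H^*(\fh_0)=\sS:=\Sym\bigl(V^*(1)\oplus V(-1)\bigr)/(q),
\]
where $q$ is the canonical pairing and the generators have degree $1$. Hence
\begin{equation}\label{ext}
\Ext^i(\Vac,R\otimes\Vac)=(R\otimes\sS^i)^H\qquad\text{for }R\in\Rep(H).
\end{equation}
Note that $\sS^i$ is a sum of irreducible $\SL(V)$-modules of dimension $i+1$, with $\Gm$-weights $-i,-i+2,\dots,i$.

\subsection{The action of the loop group}
Let $g\in G$ act on $A$ in the standard way, on $U$ by $\on{diag}(\det g^{-1},1)$, and trivially on $V$. This gives an action on $\fs$ which preserves the form and commutes with $\GL(V)$. Its differential is $\on{ad}\circ\iota$, where
\[
\iota(\zeta)=(\zeta-\tfrac12\tr\zeta)-\tfrac12(\tr\zeta)\,h_U\in\fsl(A)\oplus\fsl(U).
\]
So $G(\cK)$ acts on $\hs$ by $\Ad_g(y)=g(y)+\on{Res}\bigl(\iota(g^{-1}d_zg)\,|\,y\bigr)$.

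We have $(\iota\zeta|\iota\zeta')=\tr\zeta\tr\zeta'-\tr\zeta\zeta'$. This is the level of a central extension $\widehat G$ of $G(\cK)$ by $\Gm$, namely the difference of the determinant extensions attached to $\det$ and to the standard representation. It is split over $G(\cO)$, and $\iota$ extends to a homomorphism $\on{Lie}\widehat G\to\hs$.

Let $S$ be a smooth affine scheme, $g\in\widehat G(S)$, and let $M$ be an $\bO_S$-module in $\cA$. Define $g\cdot M$ to be the same $\bO_S$-module, with $y\in\hs$ acting as $\Ad_g^{-1}y$. If $M$ has a flat connection $\nabla$ commuting with $\hs$, then so does $g\cdot M$, namely $\nabla+\iota(g^{-1}d_Sg)$.

The element $\eta(t)$ fixes $\psi,\psi^*,a$, and $\iota(\on{diag}(1,0))=-a$. On $\eta(t)\cdot M$ the field $F(z)$ is multiplied by $t(z)^{-1}$, and $E(z)$ by $t(z)$. We lift $\eta(\cO^\times)$ to $\widehat G$ by the splitting, and we choose any lift of $\eta(z)$. Comparing \eqref{poinc} with \eqref{vertex}, we get
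\begin{equation}\label{torus}
\eta(t)\cdot M=\cP_t\otimes M,
\end{equation}
compatibly with the connections. Since $\SL(2,\cK)$ acts trivially on $\hsl(U)$, it follows that every $g\cdot M$ is again integrable.

The $\bO_S$-modules in $\cA$ form a locally Noetherian category. Its coderived category is $\QCoh(S)\otimes\cB$, because the diagonal of $S$ has a finite projective resolution. Therefore each $g$ acts by a $\QCoh(S)$-linear autoequivalence of $\QCoh(S)\otimes\cB$, commuting with $\Rep(\GL(V))$.

For the scalar matrix $g=z$, the automorphism $\Ad_g^{-1}$ agrees with conjugation by $T$ on $\psi,\psi^*,E,F$. So $T$ gives an isomorphism $\det\otimes M\simeq z\cdot M$. Together with \eqref{torus} this yields
\begin{equation}\label{transl}
\on{diag}(z^{b+m},z^b)\cdot\Vac\simeq{\det}^b(m)\otimes\Vac.
\end{equation}

\subsection{The functor}
The generating vector of $\Vac$ is killed by $\psi_n,\psi^*_n,J_n$ for $n\geq0$. By \eqref{vertex} it is also killed by $E_n,F_n$ for $n\geq0$, hence by $\fs\dbkts z$. So $\Vac$ is a quotient of the vacuum module of $\hs$, and the action of $\on{Lie}G(\cO)$ on it integrates to $G(\cO)$. Let the central $\Gm\subset\widehat G$ act by scalars. Then each $h\in(G(\cO)\times\Gm)(S)$ gives a horizontal isomorphism $h\cdot(\bO_S\otimes\Vac)\simeq\bO_S\otimes\Vac$.

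Let $x\colon S\to\Gr$ be a map from a smooth affine scheme with a lift $g\in\widehat G(S)$. Put
\[
\cV_x=g\cdot(\bO_S\otimes\Vac).
\]
This is an $\bO_S$-flat $D_S$-module in $\cA$. It is independent of the lift and compatible with pullback.

By $h$-descent and resolution of singularities, an object of $\Dmod(\Gr)\otimes\cB$ is a compatible system of objects of $\Dmod(S)\otimes\cB$ for all such $x$. Flat modules have no negative Ext groups, so no higher compatibilities are required. We obtain $\cV\in\Dmod(\Gr)\otimes\cB$, and we define
\[
\Phi(\cF)=\Gamma_{\on{dR}}(\Gr,\cF\overset!\otimes\cV).
\]
By construction $\Phi(\delta_x)=\cV_x$, and $\Phi(g_*\cF)\simeq g\cdot\Phi(\cF)$ for every point $g$ of $\widehat G$.

By \eqref{torus} we have isomorphisms $\cV_{\eta(t)x}\simeq\cP_t\otimes\cV_x$, in families. We claim that they make $\cV$ equivariant under $\cK^\times$. On a given Schubert variety the $a_j$ with $j\geq k$ act locally nilpotently on $\cV$, for some $k$. So, for $k$ large, $\cO^\times$ acts on this variety and on the relevant subcategory of $\cB$ through $\cO^\times/(1+z^k\cO)$.

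This group is connected, and the horizontal automorphisms of $\cV$ over a connected base are scalars. Hence our isomorphisms, which are the identity at $t=1$, satisfy the cocycle condition. For the same reason they are compatible as the Schubert variety grows, and they commute with the isomorphism for $t=z$. There are again no higher compatibilities to check. Thus $\Phi$ is $\Dmod(\cK^\times)$-linear.

\begin{lem}\label{adj}
The functor $\Phi$ preserves compact objects. Its right adjoint $\Psi$ is continuous and $\cK^\times$-equivariant. For a smooth $x\colon S\to\Gr$ and $Y\in\cB$, the complex of $\bO_S$-modules underlying $\Psi(Y)|_S$ is $\cHom_S(\cV_x,\bO_S\otimes Y)$.
\end{lem}

\begin{proof}
Here ``smooth'' refers to the scheme $S$. Suppose first that $S$ is also projective, of dimension $d$. The functor $\Dmod(\Gr)\to\QCoh(S)$, $\cF\mapsto\cF|_S$, has a left adjoint $\ell$, given by induction and direct image. The objects $\ell(\cE)$, for all such $S$ and all perfect $\cE$, are compact generators of $\Dmod(\Gr)$. We have
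\[
\Phi(\ell(\cE))=\Gamma(S,\cE\otimes\Omega^d_S[d]\otimes\cV_x).
\]
Locally on $S$ the module $\cV_x$ is finitely generated, so it is compact in $\QCoh(S)\otimes\cB$. By Serre duality,
\[
\RHom(\Phi(\ell(\cE)),Y)=\RHom_S(\cE\otimes\cV_x,\bO_S\otimes Y).
\]
This proves that $\Phi$ preserves compactness, and it gives the formula for $\Psi$. The formula commutes with pullback because $\cV_x$ is compact. It therefore holds for affine $S$ too, since $x$ extends to a smooth compactification. Finally, a continuous adjoint of an equivariant functor is equivariant.
\end{proof}

\subsection{End of the proof}
For $R\in\Rep(\GL(V))$ put $\sT_R=\Psi\circ(R\otimes-)\circ\Phi$. This is a continuous $\cK^\times$-equivariant functor, and we use the same symbol for its kernel on $\Gr\times\Gr$. By Lemma \ref{adj}, for $(x,y)\colon S\to\Gr\times\Gr$ we have
\[
\sT_R|_S=\cHom_S(\cV_x,R\otimes\cV_y).
\]
Stratify $\Gr\times\Gr$ by relative position. If $S$ maps to one stratum, then \'etale locally $(x,y)=(g\on{diag}(z^{b+m},z^b),g)$. Since $g$ acts by an $\bO_S$-linear autoequivalence, \eqref{ext} and \eqref{transl} give, \'etale locally,
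\begin{equation}\label{kernel}
\sT_R|_S\simeq\bO_S\otimes\bigl(R\otimes{\det}^{-b}(-m)\otimes\sS\bigr)^H.
\end{equation}

Take $R=\CC$. Since $\sS^{\SL(V)}=\CC$, the right side vanishes unless $b=m=0$, and in that case it is $\bO_S$. So the unit $\on{Id}\to\Psi\Phi$ is a map between kernels supported on the diagonal. There it restricts to a map $\bO_S\to\bO_S$, whose fiber at a point $x$ takes the identity of $\delta_x$ to the identity of $\cV_x$. Hence the unit is an isomorphism, and $\Phi$ is fully faithful. \qed

\section{Proof of Theorem \ref{thm}(3)}

\subsection{The Hecke kernels}\label{hecke}
Take $R=V$ in \eqref{kernel}. Only $\sS^1=V^*(1)\oplus V(-1)$ contributes, and it does so exactly when $(b+m,b)$ is $(1,0)$ or $(0,1)$. So $\sT_V$ is supported on the minuscule Hecke correspondence, and on it $\sT_V[1]$ is a $\cK^\times$-equivariant local system of rank one.

Each component of this correspondence is a union of simply connected projective varieties, namely Schubert varieties in the affine flag variety. The group $z^\ZZ$ permutes the components simply transitively, and $\cO^\times$ is connected. So the local system is equivariantly trivial. As $\IC^{(1,0)}=\omega_{\PP^1}[-1]$, we conclude that $\sT_V$ is convolution with $\IC^{(1,0)}$, as a $\cK^\times$-equivariant functor.

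In the same way, $\sT_{V^*}$ and $\sT_{\det^{\pm1}}$ are the convolutions with $\IC^{(0,-1)}$ and $\IC^{\pm(1,1)}$.

\begin{lem}\label{stable}
We have $\Phi(\IC^{(1,0)})\simeq V\otimes\Vac$. The image of $\Phi$ is stable under $\Rep(H)$.
\end{lem}

\begin{proof}
Put $X=\Phi(\IC^{(1,0)})$. This is the de Rham cohomology of $\cV$ along $\PP^1$, placed in degrees $-1,0,1$. It is compact. It is also $\cO^\times$-equivariant, hence supported over the trivial local system. So its cohomology objects lie in $\cC_0$ and have finite length.

Suppose that $H^{-1}(X)$ has a simple subobject $Y$, or that $H^1(X)$ has a simple quotient $Y$. The corresponding map $Y[1]\to X$ or $X\to Y[-1]$ gives a nonzero horizontal map $\bO\otimes Y\to\cV$ or $\cV\to\bO\otimes Y$ on $\PP^1$. Both modules are locally free over $\bO$, so this map is nonzero on almost all fibers. But the fibers $\cV_x=\Phi(\delta_x)$ are simple and pairwise non-isomorphic. This contradiction shows that $X\in\cA$.

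Since $\Psi(V\otimes\Vac)=\IC^{(1,0)}$, the counit is a nonzero map $\alpha\colon X\to V\otimes\Vac$. There is also a nonzero map $\beta\colon V\otimes\Vac\to X$, because by \S\ref{hecke}
\[
\Hom(V\otimes\Vac,X)=\Hom(\Vac,V^*\otimes X)=\Hom(\delta_1,\IC^{(1,0)}\star\IC^{(0,-1)})\neq0.
\]
The object $V\otimes\Vac$ is simple. So $\alpha$ is surjective and $\beta$ is injective, and $\beta\alpha\neq0$. By full faithfulness $\Hom(X,X)=\CC$. Hence $\beta\alpha$ is invertible, and $\alpha$ is an isomorphism.

Translating by $\widehat G(L)$, we see that $V\otimes\Phi(\delta_y)$ lies in the image of $\Phi_L$ for every geometric point $y$. So the cone of the counit $\Phi\sT_V\to V\otimes\Phi$ has a kernel with zero geometric fibers, and it vanishes. Thus the image of $\Phi$ is stable under $V$. It is stable under $\det^{\pm1}$, which is the action of the scalar matrix $z^{\pm1}$. It is stable under the twists $(m)$ by linearity over $\QCoh(\LS_1)$. These objects generate $\Rep(H)$.
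\end{proof}

\subsection{Essential surjectivity}
We first show that the image of $\Phi_L$ contains the simple objects of $\cC_\sigma$, for all $L$ and $\sigma$. For $\sigma=0$ these are the $R\otimes\Vac$ with $R$ irreducible, so Lemma \ref{stable} applies.

Let $\sigma$ be a nontrivial point of $\on{Spec}\bR_k$. The stabilizer in $\cO^\times$ of the point
\[
\begin{pmatrix}1&z^{-k}\\0&1\end{pmatrix}\in\Gr
\]
is $1+z^k\cO$. So its orbit carries the character local system corresponding to $\sigma$. Let $\cF$ be the direct image of this local system to $\Gr$. It is holonomic, hence compact, and $\Phi(\cF)$ is a nonzero compact object with cohomology in $\cC_\sigma$.

By Lemma \ref{fiber}, $\Phi(\cF)$ is the sum of its shifted cohomology objects. These are sums of modules $R\otimes L[\nu]/\nu^r$ with $R\in\Rep(H)$. Taking a summand and then the cone of $\nu$, we find a simple object in the image of $\Phi_L$. By Lemma \ref{stable} all the simple objects are then in the image.

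Now suppose that $\Psi(Y)=0$. Then $Y_L$ is right orthogonal to all bounded complexes with cohomology in $\cC_\sigma^\fg$. Let $X\in\cC'^{\,\fg}$ be killed by the $a_j$ with $j\geq k$. Then $\RHom(\ind X,Y)$ is a complex of $\bR_k$-modules. Up to shift, its derived fiber at a geometric point $\sigma$ is
\[
\RHom\bigl(\ind(X_L\otimes_{\bR_k}K_\sigma),Y_L\bigr),
\]
where $K_\sigma$ is the Koszul complex of $\sigma$. This fiber vanishes, because the first argument has cohomology in $\cC_\sigma^\fg$.

A complex over a Noetherian ring whose fibers all vanish is zero. So $Y=0$ by Lemma \ref{noeth}. Thus $\Psi$ is conservative, and $\Phi$ is an equivalence.

\subsection{Compatibility with the Hecke action}
Let $\mathsf E$ be the monoidal category of $\cK^\times$-equivariant endofunctors of $\Dmod(\Gr)$. Convolution gives a monoidal functor to $\mathsf E$ from the abelian Satake category, which is $\Rep(\GL(2))$ by \cite{MV}.

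The complex of maps in $\mathsf E$ between the images of $\IC^\lambda$ and $\IC^\mu$ is the cohomology of the connected stack $\cK^\times\backslash\Gr$ with coefficients in a local system with fiber $\RHom_{\Dmod(\Gr)}(\IC^\lambda,\IC^\mu)$. It has no negative cohomology, and its $H^0$ has dimension $\delta_{\lambda\mu}$. So this functor is fully faithful on mapping spaces.

Since $\Phi$ is an equivalence, $R\mapsto\sT_R$ is a monoidal functor to $\mathsf E$. By \S\ref{hecke} it takes $V$ and $\det^{\pm1}$ into the Satake category. It therefore factors through a monoidal functor between the abelian categories $\Rep(\GL(V))$ and $\Rep(\GL(2))$.

This functor takes $V$ to the standard representation and preserves $\det^{\pm1}$. So it matches the irreducible representations, and it is an equivalence. It preserves the flip on $V\otimes V$, which acts by $1$ on $\Sym^2V$ and by $-1$ on $\Lambda^2V$. By rigidity it is then symmetric, and by Tannaka duality it is the equivalence given by a basis of $V$. This completes the proof of Theorem \ref{thm}. \qed

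\subsection{The shift is necessary}\label{shift}
Suppose that Conjecture \ref{conj} also held with $\delta_t$ acting by $\cP_t$, without the shift. Comparing with $\Phi$, we would get a $\Rep(\GL(V))$-linear autoequivalence $\Theta$ of $\cB$ which preserves supports in $\LS_1$. After replacing $\Theta$ by its inverse if necessary, $\Theta(Y(1))\simeq\Theta(Y)(1)[-1]$ for all $Y$.

Put $X=\Theta(\Vac)$. By \eqref{ext} we have $\Ext^j(\Vac,\Sym^jV^*(j)\otimes\Vac)\neq0$ for all $j\geq0$. Hence $\Ext^0(X,\Sym^jV^*(j)\otimes X)\neq0$ for all $j\geq0$.

But $X$ is a finite extension of shifts of simple objects of $\cC_0$. By \eqref{ext}, the group $\Ext^i$ between two such objects vanishes when $i$ is less than the absolute value of the difference of their $\Gm$-weights. This is a contradiction for large $j$.

\end{document}
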